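\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,d}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title{The $C^{p'}$ conjecture in three dimensions for $2<p\le4$\\
and Hessian bounds for $p$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $2<p\le4$, we show that $p$-harmonic functions of three variables belong to $C^{1,\alpha}$ for some $\alpha>1/(p-1)$. This proves the $C^{p'}$ conjecture in $\R^3$ for these exponents. The proof combines two quadratic relations for the natural gradient into a weighted inequality, which is verified by separation of variables. By a separate two-point maximum principle, we find an absolute constant $\eps_0>0$ such that, in every dimension, the conjecture holds for $2<p<2+\eps_0$, and $p$-harmonic functions have locally bounded Hessians for $2-\eps_0<p<2$.
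\end{abstract}

\section{Introduction}

Let $n\ge2$ and $1<p<\infty$, and write $\Delta_pu=\diver(|\nabla u|^{p-2}\nabla u)$. Weak solutions $u\in W^{1,p}_{\mathrm{loc}}$ of $\Delta_pu=0$ are called \emph{$p$-harmonic}. Throughout the paper
\[
\eps=p-2,\qquad V_p(\nabla u)=|\nabla u|^{\frac{p-2}2}\nabla u,
\]
and $V_p(\nabla u)$ is called the natural gradient. By the classical theory \cite{DiBenedetto,Lewis,Lindqvist}, a $p$-harmonic function is smooth away from its critical points, and there is $\alpha_0=\alpha_0(n,p)>0$ such that
\begin{equation}\label{eq:classical}
\sup_{B_r}|\nabla u|+r^{\alpha_0}[\nabla u]_{C^{0,\alpha_0}(B_r)}
\le C\Big(r^{-n}\int_{B_{2r}}|\nabla u|^p\dd x\Big)^{1/p}
\le\frac Cr\sup_{B_{4r}}|u|.
\end{equation}
In the plane the optimal regularity was found by Iwaniec and Manfredi \cite{IM}.

For $p>2$, the \emph{$C^{p'}$ conjecture} states that weak solutions of $\Delta_pu=f\in L^\infty$ belong to $C^{1,1/(p-1)}_{\mathrm{loc}}$. The function $|x|^{p'}$, where $p'=p/(p-1)$, shows that no larger exponent is possible. Ara\'ujo, Teixeira, and Urbano proved the conjecture for $n=2$ in \cite{ATU17}. They also showed \cite[Theorem~2]{ATU18} that it holds for given $n$ and $p$ whenever all bounded $p$-harmonic functions in $B_1\subset\R^n$ satisfy
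\begin{equation}\label{eq:gap}
[\nabla u]_{C^{0,\alpha}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}
\end{equation}
with fixed $C$ and $\alpha\in(\frac1{p-1},1)$. See \cite[Proposition~3.2]{MWZgap} for this formulation, and \cite[Theorem~2.2]{MWZgap} for the converse.

For $n\ge3$ the conjecture has so far been known in two asymptotic regimes. Lee and Lee \cite{LeeLee} treated $2<p<2+\eps_n$, and Ma, Wang, and Zhu \cite{MWZlarge} treated $p\ge p_0(n)$, with $\eps_n$ sufficiently small and $p_0(n)$ sufficiently large. Oh determined the optimal exponent for $p>2$ close to $2$, depending on $n$ \cite{OhSharp}, and proved the conjecture for axially symmetric solutions \cite{OhAxial}. Our main theorem covers an explicit interval, which contains the conformal case $p=n=3$.

\begin{theorem}\label{thm:three}
Let $n=3$ and $2<p\le4$. There is $\alpha=\alpha(p)\in(\frac1{p-1},1)$ such that every entire $p$-harmonic function with $|\nabla u(x)|=O(|x|^\alpha)$ at infinity is affine. Moreover, \eqref{eq:gap} holds with this $\alpha$ and $C=C(p)$.
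\end{theorem}

\begin{corollary}\label{cor:three}
Let $\Omega\subset\R^3$ be open, $2<p\le4$, and $f\in L^\infty_{\mathrm{loc}}(\Omega)$. Then every weak solution of $\Delta_pu=f$ belongs to $C^{1,1/(p-1)}_{\mathrm{loc}}(\Omega)$.
\end{corollary}

Blow-ups at critical points are not known to be homogeneous, so it is not enough to study the $p$-Laplace equation on the sphere. We keep only two consequences of the equation: a pointwise bound for the divergence and the curl of $V_p(\nabla u)$ by a null Lagrangian, and the conservation of the stress--energy tensor. Both are quadratic in $V_p(\nabla u)$ and have constant coefficients. Hence we can separate variables exactly, although the equation is nonlinear. A suitable combination of the two relations then excludes all gradient growth rates in $(0,\alpha]$. The argument is in the spirit of the weighted estimates of Cordes \cite{Cordes}.

Our second theorem concerns all dimensions. For $p<2$, Balci, Diening, and Weimar \cite[Conjecture~2.28]{BDW} had conjectured that the natural gradient is $C^1$. Kauranen and Siltakoski \cite{KS} disproved this for scalar solutions when $n\ge3$ and $p$ is close to $2$. Their examples still have bounded Hessians. We show that, near $p=2$, the same is true of every solution.

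\begin{theorem}\label{thm:all}
There is an absolute constant $\eps_0>0$ with the following property. Let $n\ge2$, $0<|p-2|<\eps_0$, and $\sigma=\frac9{10}\max\{p-2,0\}$. If $u$ is $p$-harmonic in $B_1\subset\R^n$, then
\begin{equation}\label{eq:lip}
\big[|\nabla u|^\sigma\nabla u\big]_{C^{0,1}(B_{1/2})}
\le C(n,p)\|\nabla u\|_{L^\infty(B_1)}^{1+\sigma}.
\end{equation}
In particular, the following statements hold in every dimension.
\begin{itemize}
\item[(i)] If $2-\eps_0<p<2$, then $u\in C^{1,1}_{\mathrm{loc}}$ and $V_p(\nabla u)\in C^{0,p/2}_{\mathrm{loc}}$.
\item[(ii)] If $2<p<2+\eps_0$, then the $C^{p'}$ conjecture is true.
\end{itemize}
\end{theorem}

To our knowledge, the $C^{1,1}$ regularity in (i) was not known for any $p\ne2$ when $n\ge3$. The proof compares $u(y)$ with a barrier that depends on $u(x)$ and $\nabla u(x)$. It takes the concave correction of the barrier from Ishii and Lions \cite{IL}, and the comparison of first order data at one point with values at another from Andrews \cite{Andrews}. The unfavorable contact pairs are removed by exchanging the two points.

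We do not prove the full conjecture. It remains open for $n=3$ and $4<p<p_0(3)$, and for intermediate exponents when $n\ge4$. We have not computed a value for $\eps_0$.

Section~\ref{sec:weighted} proves the weighted inequality, and Section~\ref{sec:liouville} derives Theorem~\ref{thm:three} from it. Sections~\ref{sec:two} and~\ref{sec:hessian} are independent of these and prove Theorem~\ref{thm:all}. The coordinate computations are collected in the Appendix.

\section{A weighted inequality in three dimensions}\label{sec:weighted}

In this section $n=3$ and $0<\eps\le2$. Recall from \cite[Section~4]{Lindqvist} that the natural gradient $V=V_p(\nabla u)$ of a $p$-harmonic function belongs to $W^{1,2}_{\mathrm{loc}}$, with
\begin{equation}\label{eq:caccioppoli}
\int_{B_r}|DV|^2\dd x\le\frac C{r^2}\int_{B_{2r}}|V|^2\dd x.
\end{equation}
For a vector field $W$, put
\[
\Sigma(W)=\tr\big((DW)^2\big)-(\diver W)^2 .
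\]

\begin{lemma}[Two quadratic relations]\label{lem:relations}
If $u$ is $p$-harmonic and $V=V_p(\nabla u)$, then almost everywhere
\begin{gather}
(p^2-1)(\diver V)^2+2p|\curl V|^2\le\frac{\eps^2}2\Sigma(V),\label{eq:pointwise}\\
\diver\big(|V|^2I-p\,V\otimes V\big)=0.\label{eq:stress}
\end{gather}
\end{lemma}

\begin{proof}
Since $DV=0$ almost everywhere on $\{V=0\}$, we may assume $\nabla u\ne0$. Let $\nu=\nabla u/|\nabla u|$. In an orthonormal basis that starts with $\nu$, write
\[
\frac{D^2u}{|\nabla u|}=\begin{pmatrix}a&b^T\\ b&N\end{pmatrix},
\qquad\text{so that}\qquad
DV=|V|\begin{pmatrix}\frac p2a&\frac p2b^T\\ b&N\end{pmatrix}.
\]
The equation says that $\tr N=-(p-1)a$. Therefore
\[
\diver V=-\frac\eps2a|V|,\qquad |\curl V|=\frac\eps2|b||V|,\qquad
\Sigma(V)=\big((p-1)a^2+p|b|^2+|N|^2\big)|V|^2.
\]
As $N$ is a $2\times2$ matrix, $|N|^2\ge(p-1)^2a^2/2$, and \eqref{eq:pointwise} follows. The left side of \eqref{eq:stress} equals $-p(\Delta_pu)\nabla u=0$.
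\end{proof}

For $0<\gamma\le1$, set
\[
c_1=p^2-1,\qquad c_2=2p,\qquad c_3=\frac{\eps^2}2(1+2\gamma),\qquad c_4=\frac{12}5\eps\gamma .
\]
Let $r=|x|$, and let $W_r$ and $W_T$ be the radial component and the tangential part of $W$. We define
\begin{equation}\label{eq:form}
\begin{split}
\mathcal Q_\gamma(W)={}&\int\Big(c_1(\diver W)^2+c_2|\curl W|^2-\frac{\eps^2}2\Sigma(W)\Big)r^{-1-2\gamma}\dd x\\
&+c_4\int\Big(2\big(p+(p-1)\gamma\big)W_r^2-(p+2\gamma)|W_T|^2\Big)r^{-3-2\gamma}\dd x .
\end{split}
\end{equation}
The second integrand is $(|W|^2I-p\,W\otimes W):D(r^{-3-2\gamma}x)$. Thus Lemma~\ref{lem:relations} says that $\mathcal Q_\gamma(V)\le0$, up to boundary terms. We will show that $\mathcal Q_\gamma$ is positive definite for all $\gamma$ up to and slightly beyond
\[
\gamma_*=\frac p{2(p-1)}<1 .
\]
This is the growth rate of $V$ that corresponds to the growth rate $1/(p-1)$ of $\nabla u$.

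Separation of variables leads to the quantities
\begin{equation}\label{eq:PQm}
\begin{aligned}
P&=c_1(\gamma+2)^2+2c_3+2c_4\big(p+(p-1)\gamma\big),\\
Q&=c_2(\gamma+1)^2+c_3-c_4(p+2\gamma),\\
m&=c_1(\gamma+2)+c_2(\gamma+1)+c_3,
\end{aligned}
\end{equation}
and to the determinants
\[
\mathcal D_\lambda=(P+c_2\lambda)(Q+c_1\lambda)-\lambda m^2 ,
\]
where $\lambda=2,6,12,\dots$ runs through the positive eigenvalues of $-\Delta_{\mathbf S^2}$.

\begin{lemma}[The determinants]\label{lem:det}
There is $\gamma_1\in(\gamma_*,1)$ such that $P>0$, $Q>0$, and $\mathcal D_\lambda\ge c\lambda^2$ for $0<\gamma\le\gamma_1$ and all $\lambda=2,6,12,\dots$. The constant $c>0$ is uniform for $\gamma$ in compact subsets of $(0,\gamma_1]$.
\end{lemma}

\begin{proof}
All decimals in this proof are exact. Expanding \eqref{eq:PQm} gives
\begin{align*}
P&=3(\gamma+2)^2+(16+25.6\gamma+8.8\gamma^2)\eps+(5+10.8\gamma+5.8\gamma^2)\eps^2,\\
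Q&=4(\gamma+1)^2+(2-0.8\gamma-2.8\gamma^2)\eps+(0.5-1.4\gamma)\eps^2,\\
m&=10+7\gamma+(10+6\gamma)\eps+(2.5+2\gamma)\eps^2 .
\end{align*}
For $0<\gamma\le1$ and $0<\eps\le2$ we read off
\begin{equation}\label{eq:PQbounds}
0<P\le27+50.4\eps+21.6\eps^2,\qquad 2\le Q\le22 .
\end{equation}
For the lower bound on $Q$, note that $Q\ge4+(8-0.8\eps-1.4\eps^2)\gamma+(4-2.8\eps)\gamma^2$.

For $\lambda=2$, multiplication gives
\begin{align*}
\gamma^{-2}\mathcal D_2={}&12(\gamma+3)^2+(169.2+136.8\gamma+26.8\gamma^2)\eps
+(38.62+6.68\gamma-1.44\gamma^2)\eps^2\\
&-(26.48+47.2\gamma+16.24\gamma^2)\eps^3-(8.62+8.12\gamma)\eps^4 .
\end{align*}
After division by $\eps^2$, the right side is decreasing in $\eps$. At $\eps=2$ the right side equals $251.12-135.2\gamma-70.08\gamma^2>0$. Hence $\mathcal D_2>0$ for $0<\gamma\le1$.

For $\lambda=6$ we have $\mathcal D_6=\sum_{j=0}^4d_j(\gamma)\eps^j$, where
\begin{align*}
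d_0&=12(4-3\gamma-\gamma^2)^2,\\
d_1&=352-489.6\gamma-26\gamma^2+136.8\gamma^3+26.8\gamma^4,\\
d_2&=172-221.6\gamma-17.38\gamma^2+6.68\gamma^3-1.44\gamma^4,\\
d_3&=12-16\gamma+5.52\gamma^2-47.2\gamma^3-16.24\gamma^4,\\
d_4&=-5+3.2\gamma-1.42\gamma^2-8.12\gamma^3 .
\end{align*}
On $[0,1]$ one has $d_0',d_1',d_3'\le0$, $d_2'\le-200$, and $d_4'\le3.2$. Since $\eps\le2$, the function $\mathcal D_6$ is decreasing in $\gamma$. At $\gamma=\gamma_*$,
\begin{gather*}
P+6c_2=\frac{p\,(102+157.8\eps+47.4\eps^2)}{4(p-1)},\qquad
m=\frac{p\,(17+21\eps+7\eps^2)}{2(p-1)},\\
Q+6c_1=\frac{136+329.6\eps+320.4\eps^2+143.2\eps^3+23.2\eps^4}{4(p-1)^2},
\end{gather*}
and therefore
\[
\mathcal D_6\big|_{\gamma=\gamma_*}
=\frac{3p\eps^2}{200(p-1)^3}\big(842+2719\eps+1393\eps^2-564\eps^3-318\eps^4\big).
\]
The last factor is decreasing after division by $\eps^2$, and it equals $2252$ at $\eps=2$. It is thus positive. By continuity and monotonicity, $\mathcal D_6>0$ on $(0,\gamma_1]$ for some $\gamma_1\in(\gamma_*,1)$.

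Finally, for $\lambda\ge12$,
\[
\frac{\mathcal D_\lambda}\lambda-\frac{\mathcal D_6}6
=(\lambda-6)\Big(c_1c_2-\frac{PQ}{6\lambda}\Big)
\ge\frac\lambda2\Big(c_1c_2-\frac{PQ}{72}\Big).
\]
The last bracket is positive by \eqref{eq:PQbounds}, because $72c_1c_2=144(6+11\eps+6\eps^2+\eps^3)$.
\end{proof}

\begin{proposition}\label{prop:coercive}
Let $0<\gamma\le\gamma_1$. If $W\in W^{1,2}(\R^3;\R^3)$ has compact support in $\R^3\setminus\{0\}$, then
\[
\mathcal Q_\gamma(W)\ge c\int|W|^2r^{-3-2\gamma}\dd x ,
\]
where $c>0$ is uniform for $\gamma$ in compact subsets of $(0,\gamma_1]$.
\end{proposition}

\begin{proof}
By density we may assume that $W$ is smooth. Expand $r^{-\gamma}W$ in vector spherical harmonics and take the Fourier transform in $\log r$, with dual variable $\tau$. As shown in the Appendix, this is an isometry for the norm on the right side, and it splits $\mathcal Q_\gamma$ into blocks. For $\lambda=0$ there is the scalar block $P+c_1\tau^2$. For $\lambda\ge2$ there are the scalar block $Q+c_2(\lambda+\tau^2)$ and the Hermitian block
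\begin{equation}\label{eq:block}
\begin{pmatrix}
P+c_2\lambda+c_1\tau^2&-\sqrt\lambda\,\big(m-i\tau(c_1-c_2)\big)\\
-\sqrt\lambda\,\big(m+i\tau(c_1-c_2)\big)&Q+c_1\lambda+c_2\tau^2
\end{pmatrix}.
\end{equation}
The scalar blocks are bounded below by $\min\{P,Q\}$. By Lemma~\ref{lem:det}, the determinant of \eqref{eq:block} is
\[
\mathcal D_\lambda+(c_1Q+c_2P+2c_1c_2\lambda)\tau^2+c_1c_2\tau^4\ge c(\lambda+\tau^2)^2 .
\]
Its trace is positive and at most $C(\lambda+\tau^2)$. Hence its smaller eigenvalue is bounded below by a positive constant.
\end{proof}

\section{Entire solutions and the gradient estimate}\label{sec:liouville}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Choose $\alpha$ with $\gamma_*<p\alpha/2<\gamma_1$. Then $\frac1{p-1}<\alpha<1$.

Let $u$ be entire with $|\nabla u|=O(|x|^\alpha)$, let $V=V_p(\nabla u)$, and put
\[
I_\gamma(R)=\int_{|x|>R}|V|^2r^{-3-2\gamma}\dd x,\qquad
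\gamma_0=\inf\{\gamma>0:I_\gamma(1)<\infty\}.
\]
Then $\gamma_0\le p\alpha/2<\gamma_1$. We claim that $\gamma_0=0$.

Suppose that $\gamma_0>0$, and take $\gamma\in(\gamma_0,\gamma_1]$. Let $\chi$ be a radial cutoff supported in $\{R\le r\le2T\}$, equal to one on $\{2R\le r\le T\}$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/r$. In $\mathcal Q_\gamma(\chi V)$ we estimate the first integral by \eqref{eq:pointwise}. For the second integral we test \eqref{eq:stress} with $\chi^2r^{-3-2\gamma}x$. This gives
\[
\mathcal Q_\gamma(\chi V)\le C\int_{\{\nabla\chi\ne0\}}\big(r^2|DV|^2+|V|^2\big)r^{-3-2\gamma}\dd x .
\]
Cover the two annuli by balls of comparable size and apply \eqref{eq:caccioppoli}. The contribution of the outer annulus tends to zero as $T\to\infty$, since $I_\gamma(1)<\infty$. By Proposition~\ref{prop:coercive},
\[
I_\gamma(4R)\le C\big(I_\gamma(R/2)-I_\gamma(4R)\big),
\]
where $C$ is independent of $R$ and of $\gamma\in(\gamma_0,\gamma_1]$. Thus $I_\gamma(8R)\le\frac C{C+1}I_\gamma(R)$. It follows that $I_\gamma(R)=O(R^{-2\theta})$ for some $\theta>0$ independent of $\gamma$. Summing over dyadic annuli, we find that $I_{\gamma'}(1)<\infty$ for every $\gamma'>\gamma-\theta$. For $\gamma$ close to $\gamma_0$ this contradicts the definition of $\gamma_0$.

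Hence $R^{-3}\int_{B_R}|\nabla u|^p\dd x=O(R^{2\gamma})$ for every $\gamma>0$. Letting the radius tend to infinity in \eqref{eq:classical} shows that $\nabla u$ is constant.

We turn to \eqref{eq:gap}. Write $M_u(r)=\max_{\overline B_r}|\nabla u|$. There is $R>1$ with the following property. If $v$ is $p$-harmonic near $\overline B_R$ and
\begin{equation}\label{eq:growth}
M_v(1)=1,\qquad M_v(r)\le r^\alpha\quad(1\le r\le R),
\end{equation}
then $|\nabla v|\ge1/2$ in $B_1$. Indeed, by \eqref{eq:classical}, counterexamples with $R\to\infty$ and $v(0)=0$ would have a subsequence converging in $C^1_{\mathrm{loc}}$ to an entire solution. By the first part of the proof the limit is affine, and its gradient has length one, a contradiction. For such $v$ the equation is uniformly elliptic in $B_1$ with H\"older coefficients, so Schauder estimates give $|D^2v|\le C$ in $B_{1/2}$. In particular,
\begin{equation}\label{eq:small-scale}
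|\nabla v(x)-\nabla v(0)|\le C|x|^\alpha\qquad(x\in B_1).
\end{equation}

Now let $u$ be $p$-harmonic near $\overline B_1$ with $M_u(1)\le1$. Let $r_*$ be the largest $r\in[0,1]$ with $M_u(r)\ge(Rr)^\alpha$. Then $r_*\le1/R$ and $M_u(r_*)=(Rr_*)^\alpha$. For $|x|\ge r_*$ we have $|\nabla u(x)-\nabla u(0)|\le2R^\alpha|x|^\alpha$. If $r_*>0$, then $v(x)=u(r_*x)/(r_*M_u(r_*))$ satisfies \eqref{eq:growth}, and \eqref{eq:small-scale} gives $|\nabla u(x)-\nabla u(0)|\le CR^\alpha|x|^\alpha$ for $|x|<r_*$. Translation, scaling, and \eqref{eq:classical} now yield \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Combine Theorem~\ref{thm:three} with the transfer theorem \cite[Theorem~2]{ATU18} quoted in the Introduction.
\end{proof}

\section{A two-point inequality}\label{sec:two}

From now on $n\ge2$ is arbitrary and $\eps=p-2\ne0$ is small. Put
\[
(\sigma,K)=\big(\tfrac9{10}\eps,\,0\big)\quad\text{if }\eps>0,\qquad
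(\sigma,K)=\big(0,\,K_0|\eps|\big)\quad\text{if }\eps<0,
\]
where $K_0\ge1$ is an absolute constant to be chosen. Let $\beta=\sigma/(2+2\sigma)$. For $\delta\ge0$ and $\xi\ne0$, our barrier is
\begin{equation}\label{eq:barrier}
\Theta^\delta(h,\xi)=\langle\xi,h\rangle
+\frac1{2|\xi|^\sigma}\Big(|h|^2-\beta\frac{\langle\xi,h\rangle^2}{|\xi|^2}-\delta|h|^3\Big)
+\frac K8\frac{(|\xi+h|^2-|\xi|^2)^2}{|\xi|^2}.
\end{equation}
We omit $\delta$ from the notation when it is fixed, and subscripts on $\Theta$ denote partial derivatives. This section contains the algebra at a maximum point of
\begin{equation}\label{eq:two-point}
u(y)-u(x)-\Theta\big(y-x,\nabla u(x)\big).
\end{equation}

Let $h=se_1$ with $s>0$, and let $\xi=(\xi_1,\xi_2,0,\dots,0)$ be a unit vector. Put
\[
z=2\xi_1+s,\qquad R=|\xi+h|=\sqrt{1+sz},\qquad t=\xi_2^2,\qquad \eta=\Theta_h(h,\xi),
\]
and assume that $\eta\ne0$. Let $H$ be a symmetric matrix with
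\begin{equation}\label{eq:first-order}
H\Theta_\xi(h,\xi)=\eta-\xi .
\end{equation}
These are the first order conditions for \eqref{eq:two-point} when $\xi=\nabla u(x)$, $\eta=\nabla u(y)$, and $H=D^2u(x)$.

For $\zeta\ne0$ write $A(\zeta)=I+\eps\,\zeta\otimes\zeta/|\zeta|^2=T(\zeta)T(\zeta)^T$, where $T(\zeta)$ is upper triangular with positive diagonal. Define
\[
v_i=T(\xi)e_i,\qquad w_1=-T(\eta)e_1,\qquad w_i=T(\eta)e_i\quad(i\ge2).
\]
Then $\sum v_i\otimes v_i=A(\xi)$ and $\sum w_i\otimes w_i=A(\eta)$. Finally, set
\begin{align}
\mathcal E&=2\eps\big\langle H\xi-\langle H\xi,\xi\rangle\xi,\,H\Theta_\xi\big\rangle
-\sum_{i=1}^nD^2\Theta(h,\xi)\big[(w_i-v_i,Hv_i)\big],\label{eq:E}\\
X&=-\frac2{s^2}\big(\Theta(h,\xi)+\Theta(-h,\eta)\big),\label{eq:X}
\end{align}
where $D^2\Theta[\,\cdot\,]$ is the Hessian in $(h,\xi)$, viewed as a quadratic form. If the maximum of \eqref{eq:two-point} is zero, the second order condition gives $\mathcal E\le0$, and exchanging $x$ and $y$ gives $X\le0$. The next lemma shows that these cannot both hold.

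\begin{lemma}[The alternative at a contact pair]\label{lem:alternative}
There are absolute constants $K_0\ge1$ and $\eps_0>0$ such that, if $0<|\eps|<\eps_0$, then the following holds for some $\delta_0=\delta_0(p)>0$. Suppose that $0<\delta<\delta_0$ and $0<s\le5$, that $H$ satisfies \eqref{eq:first-order}, and that
\begin{equation}\label{eq:H-bounds}
\sum_{j\ge2}H_{2j}^2\le(1+K)^2,\qquad
\langle H\xi^\perp,\xi^\perp\rangle\le1+\delta s,
\end{equation}
where $\xi^\perp=(\xi_2,-\xi_1,0,\dots,0)$. Then either $\mathcal E\ge\delta s$, or $|\eta|\ge1/2$ and $X\ge\delta s/3$.
\end{lemma}

\begin{proof}
The constants $c$, $C$, and those implicit in $O(\cdot)$ are absolute in this proof. We first choose a small absolute number $z_0>0$, then $K_0$, then $\eps_0$, and finally $\delta_0$.

\emph{Reduction to two variables.}
Regard $\Theta$ as a function of $\langle\xi,h\rangle$, $|h|$, and $|\xi|$. For $j\ge3$, the derivative $\Theta_{\xi_j\xi_j}$ equals the partial derivative with respect to $|\xi|$, so
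\[
\Theta_{\xi_j\xi_j}=\frac{\sigma s^2}2\big((1-\beta)\xi_1^2-1+\delta s\big)-\frac K4s^2z^2\le0
\]
for small $\delta$. The mixed derivatives of $\Theta$ in $\xi_j$ and in $h_1$, $h_2$, or $\xi_k$ with $k\ne j$ vanish by symmetry. All the vectors $w_i-v_i$ lie in the span of $e_1,e_2$. Therefore $\mathcal E\ge E$, where $E$ is obtained from \eqref{eq:E} by projecting each $Hv_i$ onto this plane.

Only the first two rows of $H$ enter $E$. Since $\Theta_\xi/s$ is close to $e_1$, equation \eqref{eq:first-order} determines the first row from the entries $H_{2j}$, $j\ge2$. As $v_j=w_j=e_j$ for $j\ge3$, it follows that $E$ depends on $H$ only through
\[
\lambda=H_{22},\qquad \ell=\sum_{j\ge2}H_{2j}^2,\qquad\text{where}\quad\lambda^2\le\ell\le(1+K)^2 .
\]
Thus $E$ is a smooth function, independent of $n$, of $\xi$, $s$, $\lambda$, $\ell$, $\mu=\eta/|\eta|$, and the small parameters $\eps,\sigma,K,\delta$. For the purpose of Taylor expansion we treat these four parameters as independent. The formulas extend smoothly across $s=0$ if $|h|$ is replaced by $s$. In the region $R\ge1/10$, both $\mu$ and $X$ are smooth functions of the other variables.

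\emph{Linearization.}
Both $E$ and $X$ vanish when all four parameters are zero. Their linear parts in the parameters are computed in the Appendix:
\begin{align}
E_{\mathrm{lin}}={}&-\eps(1-\lambda)(\mu_1^2-\xi_1^2-2s\xi_1t)-KszJ+6\delta s\notag\\
&+\sigma\Big(s(s-z)(1+t)+\frac{s^2}2\big(4t^2-t-1+\ell(3t-4t^2)\big)\Big),\label{eq:Elin}\\
X_{\mathrm{lin}}={}&\frac\sigma2\Big(\log(1+sz)+\frac{tsz}{1+sz}\Big)
+\frac K2sz\Big(1+\frac{z^2}{2R^2}\Big)-\delta s,\label{eq:Xlin}
\end{align}
where $J=1+\xi_1z+\frac14sz\big(3-4t+\ell(4t-1)\big)$. Formula \eqref{eq:Elin} is valid with $\mu$ as an independent variable.

\emph{Exact identities.}
Let $\mathcal R$ be the reflection $x_1\mapsto-x_1$, and note that $T(\mathcal R\zeta)=\mathcal RT(\zeta)\mathcal R$. The remainders in the linearization are controlled by three facts.
\begin{itemize}
\item[(a)] If $s=0$, then $E=X=0$. Indeed, $\eta=\xi$ and $He_1=\Theta_{hh}e_1$. Only $i=1$ contributes to $E$, and its contribution is $4T_{11}^2(H_{11}-\Theta_{h_1h_1})=0$. For $X$, see \eqref{eq:Xexact}.
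\item[(b)] If $\delta=0$, then $E$ and $X$ are invariant under $(\xi_1,s)\mapsto(-\xi_1,-s)$. This follows by applying $\mathcal R$ to the configuration.
\item[(c)] If $\sigma=\delta=0$ and $z=0$, then $X=0$ and $E=-\eps s^2t(1-\lambda)$. Indeed, in this case $\eta=\mathcal R\xi$, $He_1=e_1$, and $w_i=\mathcal Rv_i$. Along $(w_i-v_i,Hv_i)$, the first and second derivatives of $\langle\xi,h\rangle+|h|^2/2$ vanish. So only the first term of \eqref{eq:E} remains.
\end{itemize}

We will prove that
\begin{equation}\label{eq:zones}
E\ge\delta s\ \text{ if }z\le0,\qquad
E+3X\ge2\delta s\ \text{ if }0\le z\le z_0,\qquad
X\ge\delta s\ \text{ if }z\ge z_0 .
\end{equation}
This implies the lemma, because $z\ge0$ gives $R\ge1$ and hence $|\eta|\ge1/2$.

\emph{The case $\eps>0$.}
Here $\lambda^2\le\ell\le1$. Suppose first that $R\ge1/10$. By (a), the functions $E/s$ and $X/s$ are smooth. By (b), they vanish at $\xi_1=s=0$ when $\delta=0$. Since $2|\xi_1|\le s+|z|$, Taylor's formula gives
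\begin{equation}\label{eq:remainder}
|E-E_{\mathrm{lin}}|+|X-X_{\mathrm{lin}}|\le C\eps^2s(s+|z|)+C(\eps+\delta)\delta s ,
\end{equation}
where $\mu=(\xi+h)/R$ in \eqref{eq:Elin}. For this $\mu$,
\[
\mu_1^2-\xi_1^2-2s\xi_1t=ts^2(1-z^2/R^2)\le ts^2 .
\]
Using also $0\le2(1-\lambda)\le3+\ell$, we obtain
\[
E_{\mathrm{lin}}\ge\frac{\eps s^2}2\Big[\frac9{10}\big(4t^2+t+1+\ell(3t-4t^2)\big)-(3+\ell)t\Big]
-\sigma(1+t)sz+6\delta s .
\]
The square bracket is affine in $\ell$. It equals $3.6t^2-2.1t+0.9$ at $\ell=0$ and $0.9-0.4t$ at $\ell=1$, so it is at least $1/2$. Together with \eqref{eq:remainder}, this proves the first inequality in \eqref{eq:zones}.

For $0\le z\le z_0$ we have $X_{\mathrm{lin}}=\frac\sigma2(1+t)sz+O(\eps s^2z^2)-\delta s$. If $z_0$ is small, then
\[
E_{\mathrm{lin}}+3X_{\mathrm{lin}}\ge\frac\eps5s(s+z)+3\delta s .
\]
For $z\ge z_0$ we have $X_{\mathrm{lin}}\ge c\eps s-\delta s$. By \eqref{eq:remainder}, the other two inequalities in \eqref{eq:zones} follow.

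If $R<1/10$, then $z<0$, $t\le1/100$, and $0.9\le s\le1.1$. Since $\mu_1^2-\xi_1^2\le t$ for every unit vector $\mu$, formula \eqref{eq:Elin} gives
\[
E\ge-2\eps t(1+2s)+\sigma s^2/2-C(\eps^2+\delta)\ge\eps/5\ge\delta s .
\]

\emph{The case $\eps<0$.}
If $z\le0$, then $\xi_1z\ge s|z|/2$ and $s|z|\le1$. Since $3-4t+\ell(4t-1)\le3+CK$, we get $J\ge3/4-CK$. If $0\le z\le z_0$ and $z_0$ is small, then $J\le5/4$.

If $R<1/10$, then $z<0$ and $s|z|\ge0.99$. By \eqref{eq:Elin}, $E\ge K/2-C(|\eps|+K^2+\delta)$, and this is at least $\delta s$ when $K_0$ is large.

Suppose that $R\ge1/10$. By (a) and (c), when $\delta=0$ the functions $E+\eps s^2t(1-\lambda)$ and $X$ vanish on the hypersurfaces $s=0$ and $z=0$, which meet transversally. They are therefore smooth multiples of $sz$. Consequently,
\begin{equation}\label{eq:negative}
\begin{aligned}
E&=|\eps|s^2t(1-\lambda)-sz\big(KJ+O(|\eps|+K^2)\big)+\delta s\big(6+O(K+\delta)\big),\\
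X&=sz\Big(\frac K2\Big(1+\frac{z^2}{2R^2}\Big)+O(K^2)\Big)-\delta s\big(1+O(K+\delta)\big).
\end{aligned}
\end{equation}
To control the first term we claim that
\begin{equation}\label{eq:lambda}
s^2(\lambda-1)\le C(Ks|z|+\delta s).
\end{equation}
If $|z|\ge s/2$, this follows from $\lambda\le1+K$. Otherwise $s/4\le|\xi_1|\le s$. By \eqref{eq:first-order},
\[
(H_{11}-1,H_{12})=\frac{Kz}2(\xi_1,\xi_2)+O(Ks|z|+\delta s).
\]
The second condition in \eqref{eq:H-bounds} reads
\[
\xi_2^2(H_{11}-1)-2\xi_1\xi_2H_{12}+\xi_1^2(\lambda-1)\le\delta s ,
\]
and \eqref{eq:lambda} follows.

Insert \eqref{eq:lambda} and the bounds for $J$ into \eqref{eq:negative}. For large $K_0$ and small $\eps_0$ and $\delta$, we find
\[
E\ge\tfrac12Ks|z|+5\delta s\quad(z\le0),\qquad
E+3X\ge\tfrac18Ksz+2\delta s\quad(0\le z\le z_0),
\]
and $X\ge\frac14Kz_0s-2\delta s$ for $z\ge z_0$. This proves \eqref{eq:zones}.
\end{proof}

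\section{The Hessian bound in all dimensions}\label{sec:hessian}

\begin{proposition}\label{prop:apriori}
Let $0<|\eps|<\eps_0$. Suppose that $u$ is $p$-harmonic near $\overline B_1\subset\R^n$ and that $0<|\nabla u|\le1$ in $\overline B_1$. Then $|\nabla u(0)|^\sigma|D^2u(0)|\le C(n,p)$.
\end{proposition}

\begin{proof}
Let $d(x)=1-|x|^2$, and let $\Lambda\ge2$ be a constant to be chosen. For $L>0$, consider the inequalities
\begin{equation}\label{eq:family}
v(x+h)-v(x)\le\frac{d(x)}L\,\Theta^{\Lambda/L}\Big(\frac{Lh}{d(x)},\nabla v(x)\Big)
\end{equation}
for $v=\pm u$, $x\in B_1$, and $|h|\le d(x)/(2\Lambda)$. The right side is at least $\langle\nabla v(x),h\rangle+L|h|^2/(8d(x))$. Since $u$ is smooth on $\overline B_1$, the inequalities hold for all large $L$.

Fix $L$ as the infimum of the numbers beyond which they all hold. Letting $h\to0$ at $x=0$ gives $|\nabla u(0)|^\sigma|D^2u(0)|\le CL$. It is therefore enough to bound $L$ in terms of $n$ and $p$. We may assume that $L>0$, and then \eqref{eq:family} holds for this $L$.

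Take $L_j\uparrow L$ and pairs $(x_j,h_j)$ that violate \eqref{eq:family} for $L_j$. The lower bound for the right side shows that $d(x_j)$ stays away from zero. After passing to a subsequence, the sign in $v=\pm u$ is fixed, $(x_j,h_j)\to(x_0,h_0)$, and $h_j/|h_j|\to e$.

We claim that $h_0\ne0$. Otherwise the second order terms of the two sides of \eqref{eq:family} would agree at $x_0$ in the direction $e$. At $h=\rho e$, the left side minus the right side would then be $a\rho^3+b|\rho|^3+O(\rho^4)$ with $b>0$. This is positive for some small $\rho$, a contradiction. So equality holds in \eqref{eq:family} at $(x_0,h_0)$, with $h_0\ne0$.

Put $\omega=|\nabla u(x_0)|$ and
\[
\rho_0=\frac{d(x_0)\omega^{1+\sigma}}L,\qquad
\delta=\frac{\Lambda\omega^{1+\sigma}}L\le\frac\Lambda L,\qquad
\vartheta(x)=\frac{d(x_0+\rho_0x)}{d(x_0)} .
\]
Replace $v$ by $v(x_0+\rho_0x)/(\rho_0\omega)$. By the homogeneity of \eqref{eq:barrier}, inequality \eqref{eq:family} becomes
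\begin{equation}\label{eq:rescaled}
v(x+h)-v(x)\le\vartheta(x)\,\Theta^\delta\Big(\frac h{\vartheta(x)},\nabla v(x)\Big)
\qquad\text{for }|h|\le\frac{\vartheta(x)}{2\delta},
\end{equation}
and the same holds for $-v$. Here $\vartheta(0)=1$, while $|\nabla\vartheta|$ and the operator norm of $D^2\vartheta$ are at most $2\delta/\Lambda$. After a rotation, equality holds at $x=0$, $h=se_1$, and $\xi=\nabla v(0)$ is a unit vector in the span of $e_1,e_2$. We show that this is impossible if $\Lambda$ is large and $\delta$ is small, both depending only on $n$ and $p$. Since $\delta\le\Lambda/L$, this bounds $L$.

First we bound $s$. Letting $h\to0$ in \eqref{eq:rescaled} gives, with $\nu=\nabla v/|\nabla v|$,
\begin{equation}\label{eq:hessian}
\pm D^2v\le\vartheta^{-1}|\nabla v|^{-\sigma}\big(I+(K-\beta)\nu\otimes\nu\big).
\end{equation}
On $B_{1/(2\delta)}$ we have $\vartheta\ge1/2$, and hence $|\nabla v(x)|^{1+\sigma}\le1+C|x|$. The equality at the contact pair now gives
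\[
-s+\frac{s^2}8+\frac K8s^2z^2\le v(h)-v(0)\le C(1+s)^{\frac{2+\sigma}{1+\sigma}} .
\]
Since either $\sigma>0$ or $K>0$, it follows that $s\le S(p)$. For small $\delta$, the contact pair and the pair obtained by exchanging its two points are thus interior to the range of \eqref{eq:rescaled}. Differentiation in the second point gives $\nabla v(h)=\Theta_h(h,\xi)=\eta$. In particular, $\eta\ne0$.

Write the right side of \eqref{eq:rescaled} as $\Theta^\delta+(\vartheta-1)G$, where $G=G(\vartheta,h,\nabla v)$. When the gradient is bounded and bounded away from zero and $|h|\le S+1$, the function $G$ and its derivatives in the first and third arguments are $O(|h|^2)$, and $G_h=O(|h|)$. From now on constants depend on $n$ and $p$, but not on $\Lambda$ or $\delta$. Applying \eqref{eq:rescaled} at the point $h$ with increment $-h$, we obtain
\begin{equation}\label{eq:reverse}
X\le C\delta s/\Lambda\qquad\text{if }|\eta|\ge1/2 .
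\end{equation}

This excludes $5\le s\le S$. Indeed, for such $s$ and $\delta=0$, formula \eqref{eq:Xexact} gives
\begin{align*}
X&\ge1-\beta-|\eta|^{-\sigma}\ge1-\frac\sigma2-3^{-\sigma}>0&&(\eps>0),\\
X&=\frac K4\Big(z^2+2sz-\frac{(2\eta_1-s)^2}{|\eta|^2}\Big)\ge K&&(\eps<0).
\end{align*}
Here we used $|\eta|\ge3$ in the first case, and $z\ge3$, $|\eta|\ge s-1$ in the second. By continuity, these bounds contradict \eqref{eq:reverse} for small $\delta$. Thus $s\le5$.

Let $\widehat H=D^2v(0)$. The first order condition in the first point gives
\[
\widehat H\Theta_\xi=\eta-\xi+O(\delta s^2/\Lambda).
\]
Since $\Theta_\xi/s$ is close to $e_1$, we can change the first row and column of $\widehat H$ by $O(\delta s/\Lambda)$ to obtain a symmetric matrix $H$ satisfying \eqref{eq:first-order}. By \eqref{eq:hessian}, it also satisfies \eqref{eq:H-bounds} when $\Lambda$ is large.

Finally, we sum the second order conditions in the directions $(v_i,w_i)$ of the two points. The terms $A(\eta):D^2v(h)$ and $A(\xi):D^2v(0)$ vanish by the equation. Differentiating the equation shows that, at the origin and for every fixed vector $\zeta$,
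\[
A(\xi):D^2\langle\nabla v,\zeta\rangle
=-2\eps\big\langle\widehat H\xi-\langle\widehat H\xi,\xi\rangle\xi,\,\widehat H\zeta\big\rangle .
\]
With $\zeta=\Theta_\xi$, this eliminates the third derivatives of $v$ and leaves the expression \eqref{eq:E} with $\widehat H$ in place of $H$. Because $\vartheta(0)=1$, the term $(\vartheta-1)G$ contributes only $O(\delta s/\Lambda)$. Replacing $\widehat H$ by $H$ causes an error of the same size. Hence $\mathcal E\le C\delta s/\Lambda$. For large $\Lambda$, this and \eqref{eq:reverse} contradict Lemma~\ref{lem:alternative}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
For $\kappa>0$, let $u_\kappa$ solve
\[
\diver\big((\kappa^2+|\nabla u_\kappa|^2)^{(p-2)/2}\nabla u_\kappa\big)=0
\]
in $B_{9/10}$, with boundary values $u$. These functions are smooth and converge to $u$ in $C^1_{\mathrm{loc}}$ as $\kappa\to0$, see \cite{Lewis}. The function $U_\kappa=u_\kappa(x)+\kappa x_{n+1}$ is $p$-harmonic in $n+1$ variables and has no critical points. Apply Proposition~\ref{prop:apriori} on balls of radius $1/4$ centered in $B_{1/2}\times\{0\}$. We obtain
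\[
|\nabla U_\kappa|^\sigma|D^2U_\kappa|\le C\sup_{B_{3/4}}(\kappa+|\nabla u_\kappa|)^{1+\sigma}
\qquad\text{in }B_{1/2}\times\{0\}.
\]
This bounds the Lipschitz constant of $|\nabla U_\kappa|^\sigma\nabla U_\kappa$, and \eqref{eq:lip} follows as $\kappa\to0$.

If $p<2$, then $\sigma=0$ and $V_p$ is $p/2$-H\"older continuous, which gives (i). If $p>2$, the inverse of $\xi\mapsto|\xi|^\sigma\xi$ is H\"older continuous with exponent $\alpha=1/(1+\sigma)>1/(p-1)$. Together with \eqref{eq:classical}, this gives \eqref{eq:gap}. Statement (ii) now follows from \cite[Theorem~2]{ATU18}.
\end{proof}

\begin{remark}
Among exponents that do not depend on $n$, the exponent $p/2$ in (i) is optimal to first order at $p=2$. For $n\ge3$, the natural gradients of the examples in \cite{KS} are homogeneous of degree $\frac p2(k_n(p)-1)$, where $k_n(2)=2$. By \cite[Proposition~4.2]{KS}, $-k_n'(2)$ is the average over $\mathbf S^{n-1}$ of
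\[
\frac{(n\omega_n^2-1)^2}{1+n(n-2)\omega_n^2}\le\frac1{1+n(n-2)\omega_n^2}+3\omega_n^2 .
\]
This average tends to zero as $n\to\infty$, since $\omega_n^2$ has average $1/n$ and $\sqrt n\,\omega_n$ converges in distribution to a Gaussian. Hence $p/2=1-\frac12(2-p)$ cannot be replaced by $1-c(2-p)$ with an absolute constant $c<1/2$.
\end{remark}

\appendix
\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We first derive the blocks used in Proposition~\ref{prop:coercive}. One has
\[
\Sigma(W)=\diver\big((W\cdot\nabla)W-W\diver W\big).
\]
Integration by parts in $\R^3$ and then on the spheres gives
\[
\int\Sigma(W)r^{-1-2\gamma}\dd x
=(1+2\gamma)\int\big(2\langle W_T,\nabla_SW_r\rangle-|W_T|^2-2W_r^2\big)r^{-3-2\gamma}\dd x,
\]
where $\nabla_S$ is the gradient on $\mathbf S^2$. Let $Y$ run through an orthonormal basis of spherical harmonics, with $-\Delta_{\mathbf S^2}Y=\lambda Y$. The fields
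\[
Y\omega,\qquad\lambda^{-1/2}\nabla_SY,\qquad\lambda^{-1/2}\omega\times\nabla_SY\qquad(\omega=x/r)
\]
form an orthonormal basis of $L^2(\mathbf S^2;\R^3)$, where the last two are omitted for $\lambda=0$. Let $a_1,a_2,a_3$ be the Fourier transforms in $\log r$ of the corresponding coefficients of $r^{-\gamma}W$. On the coefficients of $W$, the operator $r\partial_r$ acts as multiplication by $\zeta=\gamma+i\tau$. By the polar formulas for the divergence and the curl, the contribution of $Y$ to \eqref{eq:form} is the integral in $\tau$ of
\begin{align*}
&c_1\big|(\zeta+2)a_1-\sqrt\lambda\,a_2\big|^2
+c_2\big|(\zeta+1)a_2-\sqrt\lambda\,a_1\big|^2
+c_2\big(\lambda+|\zeta+1|^2\big)|a_3|^2\\
&\quad+c_3\big(2|a_1|^2+|a_2|^2+|a_3|^2-2\sqrt\lambda\operatorname{Re}(a_1\overline{a_2})\big)\\
&\quad+c_4\Big(2\big(p+(p-1)\gamma\big)|a_1|^2-(p+2\gamma)\big(|a_2|^2+|a_3|^2\big)\Big).
\end{align*}
Expanding the squares gives \eqref{eq:block} and the two scalar blocks.

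Next we derive \eqref{eq:Elin} and \eqref{eq:Xlin}. Write $\Theta=\langle\xi,h\rangle+\frac12|h|^2+g$ and $g(se_1,\xi)=\frac12s^2f(s,\xi)$. Then
\[
f=|\xi|^{-\sigma}\Big(1-\beta\frac{\xi_1^2}{|\xi|^2}-\delta s\Big)-1+\frac K4\frac{(2\xi_1+s)^2}{|\xi|^2}.
\]
Since $\eta_1=\xi_1+s+\partial_sg$, definition \eqref{eq:X} becomes
\begin{equation}\label{eq:Xexact}
X=f(s,\xi)+s\,\partial_sf(s,\xi)-f(s,\mathcal R\eta).
\end{equation}
The part of $f$ that is linear in the parameters is
\begin{equation}\label{eq:flin}
-\sigma\phi(\xi)+\frac K4\frac{(2\xi_1+s)^2}{|\xi|^2}-\delta s,
\qquad\phi(\xi)=\log|\xi|+\frac{\xi_1^2}{2|\xi|^2}.
\end{equation}
Inserting this into \eqref{eq:Xexact}, with $\eta=\xi+h$, gives \eqref{eq:Xlin}.

The remaining identities hold to first order in the parameters, and $\partial_j=\partial/\partial\xi_j$. When the parameters vanish, $He_1=e_1$, $w_1-v_1=-2e_1$, and $w_i=v_i$ for $i\ge2$. The first term of \eqref{eq:E} is therefore $2\eps s\xi_1t(1-\lambda)$. The diagonal entries of $T(\xi)$ are $1+\eps\xi_j^2/2$. Hence the quadratic part of $\Theta$ contributes
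\[
-\sum_i\big(|w_i-v_i|^2+2\langle w_i-v_i,Hv_i\rangle\big)
=4(H_{11}-1)-\eps(1-\lambda)(\mu_1^2-\xi_1^2).
\]
By \eqref{eq:first-order}, $H_{11}-1=(\partial_s-\partial_1)g/s$. The function $g$ contributes $-(2\partial_s-\partial_1)^2g-\ell\,\partial_2^2g$. Adding these terms, we get
\[
E=-\eps(1-\lambda)(\mu_1^2-\xi_1^2-2s\xi_1t)+2s(\partial_1-3\partial_s)f
-\frac{s^2}2\big((2\partial_s-\partial_1)^2+\ell\,\partial_2^2\big)f .
\]
Now insert \eqref{eq:flin}. We have $(2\partial_s-\partial_1)z=0$, and at $|\xi|=1$,
\[
\partial_1\phi=\xi_1(1+t),\quad\partial_1^2\phi=4t^2-t-1,\quad
\partial_2^2\phi=3t-4t^2,\quad\partial_j^2|\xi|^{-2}=8\xi_j^2-2 .
\]
This yields \eqref{eq:Elin}.

\end{document}
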